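\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\kb{\mathbf k}
\newcommand\Sch{\mathcal S}
\newcommand\Hs{\mathcal H}
\newcommand\Bc{\mathcal B}
\newcommand\Tc{\mathcal T}
\renewcommand\i{\mathrm i}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\let\epsilon=\varepsilon

\title[A flat second band]{A flat second band for\\ smooth periodic elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $d\geq3$ a scalar second order periodic elliptic operator with smooth real coefficients can have an eigenvalue. This disproves the conjecture that such operators have purely absolutely continuous spectrum. More precisely, the second band function can be constant, even for the Laplace--Beltrami operator of a periodic metric on $\R^d$.

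The proof treats all Aharonov--Bohm Hamiltonians of a torus at once on the universal covering, and uses a spectral flow along a nodal set to control the label of the band.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main goals}
We consider in $L^2(\R^d)$ the operator
\[
H=P+V,\qquad P=-\dv A\nabla,
\]
where the positive definite symmetric matrix $A$ and the potential $V$ are real, smooth and $L\Z^d$-periodic. With $D=-\i\nabla$ and $\kb\in\R^d$, let
\[
H_\kb=(D+\kb)\cdot A(D+\kb)+V
\]
be the Aharonov--Bohm Hamiltonian with fluxes $L\kb$ on the torus $\R^d/L\Z^d$, and let $\lambda_1(\kb)\leq\lambda_2(\kb)\leq\dots$ be its eigenvalues. The spectrum of $H$ is the union of the ranges of these band functions. It is purely absolutely continuous unless some number is an eigenvalue of every $H_\kb$. Such a number is an eigenvalue of $H$, and one speaks of a \emph{flat band}.

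A long-standing conjecture says that scalar second order operators with smooth periodic coefficients have no flat bands, see~\cite{KL} and~\cite[Section~6]{Ku}. Our goal is to disprove it in all dimensions $d\geq3$, and to do so with the lowest band for which this is possible.

\subsection{Earlier results and the spectral flow construction}
The conjecture was proved for $A=I$ by Thomas~\cite{Th}, and with a magnetic potential added by Sobolev~\cite{So}. For variable $A$ it holds when $d=2$, see~\cite{Mo,KL}. In higher dimensions the following result, obtained with Dirichlet-to-Neumann operators, allows a variable metric.

\begin{theorem}[\cite{Fr}]\label{thm:Fr}
If $H$ commutes with the reflection $x_1\mapsto-x_1$, then its spectrum is absolutely continuous.
\end{theorem}

In the other direction, Filonov~\cite{Fi} found for $d\geq3$ a periodic operator with a compactly supported eigenfunction. Its coefficients are H\"older continuous of every order less than one, and unique continuation rules out this mechanism for Lipschitz coefficients. Flat bands also occur on abelian coverings of certain manifolds other than tori~\cite{KOS}. To our knowledge, the case of smooth coefficients on $\R^d$ has remained open.

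Our starting point is the work of Helffer and Persson Sundqvist~\cite{HS}. They begin with a partition and attach to it an Aharonov--Bohm Hamiltonian for which it is nodal, which amounts to working on a covering. Extending an idea of Berkolaiko--Cox--Marzuola~\cite{BCM}, they then add to the quadratic form the term $\sigma\int_\Gamma|f|^2$, where $\Gamma$ is the nodal set. The given eigenfunction is not affected. As $\sigma\to+\infty$, the number of eigenvalues at or below its energy drops to the number of nodal domains.

\subsection{New results}
We use this flow to modify an operator, rather than to compute a deficiency. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq3$. There exist a $\Z^d$-periodic trigonometric polynomial $A$, which can be taken arbitrarily close to $I$ in $C^\infty$, an integer $L$ and a real $V\in C^\infty(\R^d/L\Z^d)$ such that
\[
\lambda_1(\kb)<0=\lambda_2(\kb)<\lambda_3(\kb)\qquad\text{for all }\kb\in\R^d.
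\]
In particular, $0$ is an isolated eigenvalue of $H$ in $L^2(\R^d)$.
\end{theorem}

The potential can be absorbed in the metric.

\begin{theorem}\label{thm:LB}
Let $d\geq3$. There is a smooth $\Z^d$-periodic Riemannian metric $g$ on $\R^d$, with constant determinant, such that the second band function of $-\Delta_g=-\dv g^{-1}\nabla$ is constant.
\end{theorem}

\begin{remark}
Both the dimension and the label are optimal: there are no flat bands for $d\leq2$, and $\lambda_1$ is never constant, by the strict diamagnetic inequality. We also see that the symmetry in Theorem~\ref{thm:Fr} cannot be dropped. Our $V$ is not claimed to be analytic.
\end{remark}

Let us describe the proof informally. For a suitable $A$, the equation $PU=0$ has approximate solutions $U=e^{-\Phi}u$ with $\Phi$ growing like a large power of $|x|$, and with $u$ a sum of Gaussian beams. We make the nodal partition of such a function the nodal partition of an exact solution, for a decaying potential. After a surgery which leaves two nodal domains, the spectral flow makes this solution Courant sharp.

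It remains to make the potential periodic. One potential must then correct the errors on all sheets of the covering. If the beams are in general position, different sheets hardly interact, except at one point for each pair of sheets. There a scalar compatibility condition appears, and Green's formula shows that it is satisfied.

Besides~\cite{HS,BCM}, we borrow the bracket condition and the Gaussian quasimodes from H\"ormander~\cite{Ho}, and the commutator argument in Lemma~\ref{lem:par} from Beals (see~\cite{Zw}). For the geometry of the bracket see~\cite{DKSU}. Fast decay produced by increasing frequencies goes back to Pli\'s~\cite{Pl} and Meshkov~\cite{Me}. Solving modulo a cokernel which is then removed by an identity is a familiar device in gluing constructions.

\subsection{Outline}
Section~\ref{sec:weights} contains the notation and the construction of $A$ and $\Phi$. The beams are introduced in Section~\ref{sec:beams}, and the spectral flow is applied in Section~\ref{sec:flow}. In Section~\ref{sec:per} we periodize the potential and prove the two theorems. Appendix~\ref{app} tests the construction on two cases where it has to fail.

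\section{Coverings and weights: Notation and definitions}\label{sec:weights}

Throughout, $d\geq3$, $\Sch$ is the Schwartz space, $\|\cdot\|$ is the $L^2$ norm, and $f^j=f(\cdot+j)$. We fix a smooth nonincreasing function $\vartheta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$.

\subsection{Lifting to the covering}
\begin{lemma}\label{lem:cover}
If $HU=0$ and $U\neq0$ decays faster than every exponential, then $0$ is an eigenvalue of every $H_\kb$.
\end{lemma}

\begin{proof}
The function $\sum_{j\in L\Z^d}e^{-\i\kb\cdot(x+j)}U(x+j)$ lies in $\ker H_\kb$. It is analytic in $\kb$ and not identically zero, so it is nonzero for a dense set of $\kb$. The eigenvalues of $H_\kb$ are continuous in $\kb$.
\end{proof}

\subsection{Good and bad directions}
For a real function $\Phi$, with $\theta=\nabla\Phi$, the operator $Q=e^{\Phi}Pe^{-\Phi}$ has principal symbol $q=(\xi+\i\theta)\cdot A(\xi+\i\theta)$. Its zero set over $x$ is
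\[
\Sigma_x=\{\xi:\ \xi\cdot A\theta=0,\ \xi\cdot A\xi=\theta\cdot A\theta\},
\]
a round $(d-2)$-sphere for the scalar product $A(x)$. Means over $\Sigma_x$ refer to this structure. With $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$, the function $b_\Phi=\frac14\{\operatorname{Re}q,\operatorname{Im}q\}$ equals
\begin{equation}\label{eq:bracket}
\begin{split}
b_\Phi={}&\Phi''(A\xi,A\xi)+\Phi''(A\theta,A\theta)\\
&+\xi\cdot(\partial_{A\xi}A)\theta-\tfrac12\xi\cdot(\partial_{A\theta}A)\xi+\tfrac12\theta\cdot(\partial_{A\theta}A)\theta .
\end{split}
\end{equation}
This is the sum of the covariant Hessians of $\Phi$ in the directions $A\xi$ and $A\theta$, for the metric $g=A^{-1}$. Hence its mean over $\Sigma_x$ is
\begin{equation}\label{eq:mean}
(d-1)^{-1}|\nabla_g\Phi|^{4-d}\dv_g\bigl(|\nabla_g\Phi|^{d-2}\nabla_g\Phi\bigr).
\end{equation}
For a large integer $M$ we put
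\[
\mu=\langle x\rangle^M,\qquad\kappa=-\mu^{-3}b_\Phi,\qquad\kappa^*(x)=\max_{\Sigma_x}\kappa,\qquad\Psi_j=\Phi+\Phi^j.
\]

\begin{proposition}\label{prop:weight}
Given $M$, there are a $\Z^d$-periodic trigonometric polynomial $A$ arbitrarily close to $I$, a real $\Phi\in C^\infty(\R^d)$ and a number $L_0$ with the following properties.
\begin{enumerate}[(i)]
\item $|\partial^\alpha\Phi|\leq C_\alpha\mu$ for $|\alpha|\geq1$. For large $|x|$, $|\nabla\Phi|\asymp\mu$ and $\Phi\asymp|x|\mu$.
\item For large $|x|$, $\kappa^*(x)\geq1/|x|$, and $|\kappa|\leq C\kappa^*(x)$ on $\Sigma_x$.
\item For $j\in2\Z^d$ with $|j|\geq L_0$, the function $\Psi_j$ has a critical point $x_j$ with $|x_j+j/2|\leq1$ and $\Psi_j''(x_j)\geq c|j|^{M-1}$. For all $x$, with $\Lambda=(|x|+|j|)^{M-1}$,
\[
|\nabla\Psi_j(x)|\geq c\Lambda|x-x_j|,\qquad|\nabla\Phi(x+j)-\nabla\Phi(x)|\geq c\Lambda.
\]
\end{enumerate}
\end{proposition}

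\begin{proof}
\emph{Step 1: a cell problem.} Let $F_1,F_2,\dots$ be a basis of the symmetric matrices, and
\[
A=I+t\sum_{i=1}^d\sum_lF_l\cos(2\pi lx_i).
\]
For $|\omega|=1$ we look for $\ell_\omega=\omega\cdot x+\psi(x,\omega)$, with $\psi$ periodic and $\psi(0,\omega)=0$, such that the divergence in~\eqref{eq:mean} vanishes for $\ell_\omega$. At $t=0$ the linearized operator is $\Delta+(d-2)\partial_\omega^2$. The implicit function theorem gives, for small $t$, a unique small solution. It is smooth in $(x,\omega,t)$, is $O(t)$ with all derivatives, is odd in $\omega$, and is analytic in $x$ by elliptic regularity. We extend $\psi$ to be homogeneous of degree one in its second variable.

Let $v(x,\omega)$ be the mean of $b_{\ell_\omega}^2$ over the characteristic sphere. It is even in $\omega$. We claim that $v(\cdot,\omega)\not\equiv0$. By~\eqref{eq:bracket}, the mode $F_l\cos(\nu\cdot x)$, with $\nu$ parallel to the $i$th axis, contributes to $b_{\ell_\omega}$ at first order in $t$ the function $-t\sin(\nu\cdot x)$ times
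\[
c\bigl((\nu\cdot e)^2+(\nu\cdot\omega)^2\bigr)+(\nu\cdot e)\,e\cdot F_l\omega-\tfrac12(\nu\cdot\omega)(e\cdot F_le-\omega\cdot F_l\omega).
\]
Here $e\perp\omega$, $|e|=1$, and $c$ does not depend on $e$. Choose $i$ with $\omega_i\neq0$. The matrices for which this expression vanishes for some $c$ and all $e$ form a subspace independent of $l$. Those among them which annihilate $\omega$ span at most a line, while the symmetric forms on $\omega^\perp$ have dimension at least three. So some $F_l$ is not in the subspace. By compactness the claim holds for all $\omega$ if $t>0$ is small. By analyticity and compactness, the measure of $\{x\in[0,1]^d:v(x,\omega)\leq\eta\}$ tends to $0$ with $\eta$, uniformly in $\omega$.

\emph{Step 2: the main term.} Let $p(x)=|x|^{M-1}x$ and
\[
\Phi_1=\frac{|x|^{M+1}}{M+1}+\psi(x,p(x)),
\]
smoothed near the origin. Away from the origin,
\[
\nabla\Phi_1(x+j)=N(x,x+j)+p'(x+j)\nabla_p\psi(x,p(x+j)),
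\]
where $N(x,z)=p(z)+\nabla_x\psi(x,p(z))$. The map $N$ is odd in $z$, and $\partial_zN=p'(z)+O(t|z|^{M-1})$. Thus, for small $t$,
\[
|N(x,z)-N(x,z')|\geq c(|z|+|z'|)^{M-1}|z-z'|.
\]
The remaining term is $O(t\Lambda\dist(x,\Z^d))$, because $\psi(0,\cdot)=0$. Put $\Psi_j^1=\Phi_1+\Phi_1^j$. For large $j\in2\Z^d$ we obtain
\[
|\nabla\Psi^1_j(x)|\geq c\Lambda|x+j/2|,\qquad|\nabla\Phi_1(x+j)-\nabla\Phi_1(x)|\geq c\Lambda|j|,
\]
and $\nabla\Psi^1_j(-j/2)=0$. Differentiating, and using again that $N$ is odd, we get $(\Psi_j^1)''=2p'(j/2)+O(t\Lambda)+O(\Lambda/|j|)\asymp\Lambda I$ on $|x+j/2|\leq1$. We now fix $t$.

\emph{Step 3: moving the critical points.} Fix a small $\delta>0$. By Step~1 and compactness, there are $r_0\in(0,\delta)$ and points $y_k=y_{-k}$, for $k\in\Z^d\setminus0$, such that $|y_k|\leq\delta$ and $v(\cdot,k/|k|)\geq r_0$ on $B(y_k,2r_0)$. Summing over large $k$, set
\[
\Phi_2=-\tfrac12\sum_k\vartheta(4|x-k|)\,\nabla\Psi^1_{-2k}(k+y_k)\cdot(x-k).
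\]
The vectors in this sum agree for $k$ and $-k$, and the derivatives of $\Phi_2$ are $O(\delta|x|^{M-1})$. For $j=-2k$ and $|x-k|\leq1/4$, the gradient of $\Psi^1_j+\Phi_2+\Phi_2^j$ is $\nabla\Psi^1_j(x)-\nabla\Psi^1_j(k+y_k)$. So for small $\delta$, (iii) holds for $\Phi_1+\Phi_2$, with critical point $k+y_k$.

\emph{Step 4: correcting the mean.} Let $\mathcal M_\omega f$ be the mean of $f''(A\xi,A\xi)+f''(A\nabla\ell_\omega,A\nabla\ell_\omega)$ over the characteristic sphere of $\ell_\omega$. This is an elliptic operator on the torus. By the Fredholm alternative we can solve
\[
\mathcal M_\omega\psi_3=c(\omega)-\vartheta(v/\eta),\qquad\psi_3(0,\omega)=0,
\]
smoothly in $\omega$. As $\eta\to0$, the constant $c(\omega)$ tends to $0$, and $\psi_3\to0$ in $C^1$ with respect to $x$, by $W^{2,p}$ estimates. By interior Schauder estimates, $\psi_3(\cdot,\pm k/|k|)\to0$ in $C^2(B(y_k,r_0))$. All of this is uniform. For large $|x|$ we put
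\[
\Phi=\Phi_1+\Phi_2+C_1|x|^{M-1}\psi_3(x,x/|x|),
\]
and we cut off the last term near the origin. Given $C_1$, we take $\eta$ small and then $L_0$ large. The last term then perturbs $\nabla\Psi_j$ everywhere, and $\Psi_j''$ on $B(k+y_k,r_0)$, by an arbitrarily small multiple of $\Lambda$. So (iii) persists, and (i) is clear.

With $\omega=x/|x|$, the function $\kappa$ on $\Sigma_x$ is, after rescaling the sphere, $-b_{\ell_\omega}+O(1/|x|)$. Its mean is
\[
|x|^{-1}\bigl(O(1)-C_1\mathcal M_\omega\psi_3\bigr)+O(|x|^{-2}),
\]
where the $O(1)$ does not depend on $C_1$ and $\eta$ as long as $C_1\|\psi_3\|_{C^1}\leq1$. If $C_1$ is large, the mean is at least $1/|x|$ where $v\leq\eta$. Where $v\geq\eta$ we have $\kappa^*\geq c>0$, since $b_{\ell_\omega}$ has mean zero. Finally, $\kappa$ is a quadratic form on $\Sigma_x$ whose mean is $O(1/|x|)=O(\kappa^*)$. Hence $|\kappa|\leq C\kappa^*$.
\end{proof}

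For large $|x|$ we call a point of $\Sigma_x$ \emph{good} if $\kappa\geq\frac34\kappa^*$ and \emph{bad} if $\kappa\leq\frac12\kappa^*$. Both notions are invariant under $\xi\mapsto-\xi$. By (ii), the good set contains a cap of radius $c\mu$. As $\kappa$ is uniformly Lipschitz in $x$,
\begin{equation}\label{eq:sep}
|\xi-\eta|\geq c\mu(x)\quad\text{if $(x,\xi)$ is good, $(y,\eta)$ is bad and $|x-y|\leq c/|x|$.}
\end{equation}
We have $x_{-j}=x_j+j$, and the spheres over $x_j$ and $x_j+j$ coincide. The second line of~\eqref{eq:bracket} is odd in $\theta$ and $\Psi_j''(x_j)>0$, so
\begin{equation}\label{eq:opp}
b_\Phi(x_j,\xi)+b_\Phi(x_j+j,\xi)>0 .
\end{equation}
Thus good directions near $x_j+j$ are close to bad directions at $x_j$.

\subsection{Shells and packets}
For large $n$ we write
\[
h=2^{-n},\quad R=h^{-1/M},\quad r=Rh^{1/2},\quad m=\lceil h^{-1/300}\rceil,
\]
and $\Omega_n(a)=\{2^{n-a}\leq\mu\leq2^{n+a}\}$. The letter $\epsilon$ denotes a quantity $C_d/M$, where $C_d$ depends only on $d$ and is enlarged finitely many times. We take $M$ so large that $\epsilon$ is much smaller than $\epsilon_0=1/(10^4d)$. We write $a\lesssim b$ for $a\leq Ch^{-\epsilon}b$, with $C$ independent of $n$ and $L$. \emph{Negligible} means $O(h^N)$ for every $N$, relative to the norm of the data. The norm of $H_h^k$ is the Sobolev norm defined with $hD$.

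Distances in phase space are measured by $|y-y'|+h|\eta-\eta'|$. Let $\Bc_n(w)$ be the $w$-neighborhood of the set of bad points over $\Omega_n(6)$. Fix a real $\gamma\in C_c^\infty$ with $\|\gamma\|=(2\pi)^{-d/2}$. For $Y=(y,\eta)$ put
\[
\gamma_Y=h^{-d/4}\gamma\bigl(h^{-1/2}(x-y)\bigr)e^{\i\eta\cdot x},\qquad\Tc_nf(Y)=\langle f,\gamma_Y\rangle .
\]
The map $\Tc_n$ is an isometry into $L^2(dy\,d\eta)$. We say that $f$ is \emph{concentrated} on a set if, for all $N$, $\langle h\eta\rangle^N\Tc_nf$ is negligible in $L^2$ outside it. We also put
\[
[f]_n=\|\Tc_nf\|_{L^2(\Bc_n(h^{1/9}))}.
\]

Let $\|f\|_{Y,N}$ be the sum of the norms $\|((x-y)/r)^\alpha(h(D-\eta)/r)^{\alpha'}f\|$ over $|\alpha|+|\alpha'|\leq N$. We call $f$ a \emph{packet} at $Y$ if $\|f\|_{Y,N}\lesssim h^{d/4}$ for all $N$. By the Sobolev inequality this means that, for all $\alpha$ and $N$,
\begin{equation}\label{eq:packet}
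|\partial^\alpha(e^{-\i\eta\cdot x}f)|\lesssim(r/h)^{|\alpha|}\langle(x-y)/r\rangle^{-N}.
\end{equation}
An operator $G$ is \emph{admissible} if $G$ and all its iterated commutators with the operators $x_i/r$ and $hD_i/r$ have norm $O(1)$. It is then uniformly bounded for the norms $\|\cdot\|_{Y,N}$, also with extra factors $hD$ inserted. Consequently
\[
|\langle G\gamma_Y,\gamma_{Y'}\rangle|\leq C_N\langle\dist(Y,Y')/r\rangle^{-N},
\]
and $G$ enlarges the set on which a function is concentrated by at most $h^{1/4}$.

\section{The Gaussian beam construction}\label{sec:beams}

\subsection{A parametrix away from the bad set}
We use the Weyl calculus for the class $S_\delta$ of symbols with $|\partial^\alpha p|\leq C_\alpha h^{-\delta|\alpha|}$. This includes the sharp G\aa rding inequality: $p^{\mathrm w}\geq-Ch^{1-2\delta}$ if $p\in S_\delta$ is nonnegative~\cite[Chapter~4]{Zw}. An operator is called real if it commutes with complex conjugation.

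\begin{lemma}\label{lem:par}
There are real operators $E_n$, with values supported in $\Omega_n(4)$, such that $R^{-1}h^{-3/2}(1-h^2\Delta)E_n$ is admissible and
\begin{equation}\label{eq:par}
\|(1-QE_n)\chi f\|_{H^1_h}\lesssim[f]_n+O(h^\infty)\|f\|_{L^2(\Omega_n(3))}
\end{equation}
for cutoff functions $\chi$ supported in $\Omega_n(2)$ with uniformly bounded derivatives.
\end{lemma}

\begin{proof}
Multiply $\Phi$ by a smooth compactly supported function of $h\mu$ which equals $1$ on $\Omega_n(5)$, and let $Q_n$ be the resulting conjugated operator. Then $T_1=h^2Q_n(1-h^2\Delta)^{-1}$ has a symbol in $S_0$. Its principal part $\tau$ is elliptic at large frequencies. Put
\[
\tilde\kappa=-\{\operatorname{Re}\tau,\operatorname{Im}\tau\},\qquad a=\vartheta(h^{-1/4}|\tau|^2)\,\vartheta(R^2\tilde\kappa)\in S_{1/8}.
\]
For a large constant $C$ we have $Ch^{-1/4}|\tau|^2+\tilde\kappa+Ca^2\geq R^{-2}$ everywhere. Writing $T_1=A_1+\i A_2$ with $A_1,A_2$ self-adjoint, we have $T_1T_1^*=A_1^2+A_2^2+h\tilde\kappa^{\mathrm w}+O(h^2)$. Therefore
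\begin{align*}
h^{-1}T_1T_1^*+C(a^{\mathrm w})^2&\geq\bigl(Ch^{-1/4}|\tau|^2+\tilde\kappa+Ca^2\bigr)^{\mathrm w}-O(h^{3/4})\\
&\geq R^{-2}-O(h^{1/2}).
\end{align*}
So the row $T=(Rh^{-1/2}T_1,\,Ra^{\mathrm w})$ satisfies $TT^*\geq c$. All commutators of $T$ of positive order with $x_i/r$ and $hD_i/r$ are $O(1)$. With $N=(TT^*)^{-1}$, the operators $N$, $T^*N$, $NT$ and $T^*NT$ are $O(1)$. A commutator of any of these four is a sum of products of these four and of commutators of $T$ and $T^*$. By induction, the two components $G_1,G_2$ of $T^*N$ are admissible.

Let $\chi'$ be a cutoff equal to $1$ on $\Omega_n(3)$ and supported in $\Omega_n(4)$, and put $E_n=Rh^{3/2}\chi'(1-h^2\Delta)^{-1}G_1$. All these operators are real, since $a$ is even in $\xi$. We find
\[
(1-QE_n)\chi=R\chi'a^{\mathrm w}G_2\chi-Rh^{3/2}[Q,\chi'](1-h^2\Delta)^{-1}G_1\chi .
\]
The last term is negligible from $L^2$ to $H^1_h$, because the supports of $\chi$ and $\nabla\chi'$ are far apart. Over $\Omega_n(5)$, the support of $a$ lies within $Ch^{1/8}$ of characteristic points where $\kappa\leq CR^{-2}$, and these are bad. Inserting $\Tc_n^*\Tc_n$ to the right of $\chi$ gives~\eqref{eq:par}.
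\end{proof}

\subsection{The beams}
Let $Y=(y,\eta)$ be good, with $y\in\Omega_n(1)$. Let $\alpha=h\partial_\xi q(Y)$ and $\alpha'=h^2\partial_xq(Y)$. The real and imaginary parts of $\alpha$ are uniformly independent, and
\[
s=-\operatorname{Im}(\bar\alpha\cdot\alpha')/|\alpha|^2\in[c/R,C].
\]
This choice of $s$ is exactly the condition for the existence of a real symmetric matrix $S=O(1)$ with $(S+\i s)\alpha=-\alpha'$. The Gaussian
\[
\varphi_Y^0=\exp\Bigl(\i\eta\cdot(x-y)+\frac{\i}{2h}(x-y)\cdot(S+\i s)(x-y)\Bigr)
\]
is a packet at $Y$, annihilated by the linear part of $q$ at $Y$. So $hQ\varphi^0_Y$ is a packet. With a cutoff $\chi$ as in Lemma~\ref{lem:par}, equal to $1$ within distance one of $\Omega_n(1)$, we set
\[
\varphi_Y=\chi\varphi_Y^0-E_n\chi Q\varphi^0_Y .
\]
Then $h^{-1/2}(\varphi_Y-\varphi_Y^0)$ is a packet. By \eqref{eq:sep} and \eqref{eq:par}, $Q\varphi_Y$ is negligible, and by interpolation so are its derivatives.

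For each $n\geq n_0$ and each $y\in h^{1/2}\Z^d\cap\Omega_n(1)$, choose $d-1$ good caps of radius $c\mu$ in $\Sigma_y$, such that any $d-1$ vectors, one from each cap, are uniformly independent. Draw $m$ points $\xi_\beta$ uniformly from each cap, and numbers $\zeta_\beta$ uniformly from $\{1\leq|\zeta|\leq2\}\subset\mathbb C$, all independently. Put $x_\beta=y$ and
\[
\varphi_\beta=m^{-1/2}\zeta_\beta\,\varphi_{(y,\xi_\beta)}.
\]
To each $\beta$ we add an index $\bar\beta$ with $\varphi_{\bar\beta}=\overline{\varphi_\beta}$, $x_{\bar\beta}=x_\beta$ and $\xi_{\bar\beta}=-\xi_\beta$. Let $u_n$ be the sum of the $\varphi_\beta$ of level $n$, and
\[
u_\circ=\sum_nu_n,\qquad\rho=\sum_\beta|\varphi_\beta|^2 .
\]
Then $u_\circ$ is real and $Qu_\circ\in\Sch$. On $\Omega_n(1)$ we have
\[
|(hD)^\alpha u_\circ|\lesssim m^{1/2},\qquad c\leq\rho\lesssim1,\qquad|\partial^\alpha\rho^{-1}|\leq C_\alpha h^{-(1/2+\epsilon)|\alpha|}.
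\]

\subsection{General position}
We say that $\beta$ is \emph{near} $y$ if $|x_\beta-y|\leq h^{1/2-\epsilon_0}$. Other beams are negligible at $y$. Put $w_0=h^{1/10}$ and $w_1=h^{1/30}$.

\begin{lemma}\label{lem:gen}
The $\xi_\beta$ and $\zeta_\beta$ can be chosen so that (c) below holds, and so that for every $C_0$ there is $K$, independent of $n$, for which (a) and (b) hold.
\begin{enumerate}[(a)]
\item Let $w\in\{w_0,w_1\}$ and $(y,\eta)\in\Bc_n(C_0w)$. Let $j\in2\Z^d$, with $j=0$ or $|j|\geq L_0$, satisfy $C_0^{-1}\leq h\mu(y+j)\leq C_0$. Call a pair $(\beta,\beta')$ \emph{exceptional} if $j=0$ and $\beta'=\bar\beta$, or if $j\neq0$ and
\[
|y-x_j|+h|\eta+\xi_{\beta'}|\leq w^{1/2}/C_0 .
\]
Then at most $K$ non-exceptional pairs, with $\beta$ near $y$ and $\beta'$ near $y+j$, satisfy $h\dist(\eta+\xi_\beta+\xi_{\beta'},\Sigma_{y+j})\leq C_0w$.
\item For $y\in\Omega_n(6)$, at most $K$ pairs near $y$ with $\beta'\neq\bar\beta$ satisfy $h|\xi_\beta+\xi_{\beta'}|\leq C_0h^{1/60}$.
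\item $|u_\circ|+|\nabla u_\circ|\geq|x|^{-C}$ for some $C$ and all large $|x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a fact about the spheres $S(\theta)=\{\xi\perp\theta:|\xi|=|\theta|\}$. Let $|\theta|=1$, let $\theta'$ and $\zeta$ be bounded, and put $\delta=|\zeta|+\min_\pm|\theta\pm\theta'|$. Then
\begin{equation}\label{eq:spheres}
\bigl|\{\xi\in S(\theta):\dist(\zeta+\xi,S(\theta'))\leq w\}\bigr|\leq C(w/\delta)^{1/2}.
\end{equation}
Indeed, on this set the affine functions $\theta'\cdot(\xi+\zeta)$ and $2\zeta\cdot\xi+|\zeta|^2+1-|\theta'|^2$ of $\xi\in\theta^\perp$ are $O(w)$. If all their coefficients are at most $s$, with $s$ small, then $\theta'=a\theta+O(s)$ and $\zeta=b\theta+O(s)$, where $ab=O(s)$ and $a^2=1+b^2+O(s)$. This forces $\delta=O(s)$. So some coefficient is at least $c\delta$, and \eqref{eq:spheres} follows because $d\geq3$.

Fix $y,\eta,j$ and a pair. We claim that, given either of its two frequencies, the probability that the pair is counted in (a) is at most $h^{1/120-\epsilon}$. We apply~\eqref{eq:spheres} in the scalar product $A(y)=A(y+j)$, with frequencies rescaled.
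\begin{itemize}
\item If $\xi_\beta$ is given, then $\zeta=\eta+\xi_\beta$, and $\delta\geq c$ by~\eqref{eq:sep}. The same applies if $j=0$ and $\xi_{\beta'}$ is given.
\item If $j\neq0$ and $\xi_{\beta'}$ is given, then $\zeta=\eta+\xi_{\beta'}$. Since the pair is not exceptional, Proposition~\ref{prop:weight}(iii) gives $\delta\geq cw^{1/2}/R$.
\item If $j=0$ and $\beta'=\beta$, there is only one random frequency. We compare $S(2\theta)$ with $S(\theta)$, and $\delta\geq c$.
\end{itemize}
In (b) the corresponding probability is at most $Ch^{1/60}$.

There are at most $Cm^2h^{-2d\epsilon_0}$ candidate pairs. Among more than $(4K)^2$ pairs we can select $K$, each involving a random frequency absent from the previous ones. So the probability of counting more than $(4K)^2$ pairs is at most
\[
(Cm^2h^{-2d\epsilon_0}h^{1/120-\epsilon})^K\leq h^{K/1000}
\]
for small $h$. After doubling $C_0$ it suffices to let $(y,\eta)$ run through an $h$-net. The number of triples $(y,\eta,j)$ is then polynomial in $1/h$. For large $K$ the Borel--Cantelli lemma gives (a) and (b) almost surely, for all integers $C_0$. The finitely many remaining $n$ are absorbed by enlarging $K$.

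We fix such frequencies and turn to (c). Let $x$ lie at distance at least one from the complement of $\Omega_n(1)$. Choose $2^d$ beams such that the vectors $x_\beta-x$ lie one in each orthant, with coordinates of modulus between $h^{1/2}$ and $2h^{1/2}$. Varying $\zeta_\beta$ in a suitable real direction changes the jet $(u_\circ,\nabla u_\circ)(x)$ at a rate $\asymp m^{-1/2}$ times
\[
\bigl(1,\nabla\log|\varphi_\beta|(x)\bigr)=\bigl(1,\,s_\beta(x_\beta-x)/h+O(h^{-\epsilon})\bigr).
\]
Every unit covector has modulus at least one on one of these vectors, as we see by choosing the orthant according to its signs. So the jet has a probability density bounded by a power of $1/h$. It is Lipschitz in $x$ with constant $h^{-3}$. Using a net of mesh $th^3$, the probability that it is smaller than $t$ at some such $x$ is at most $h^{-C}t^{d+1}t^{-d}$. We take $t=h^{C+1}$ and apply Borel--Cantelli again.
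\end{proof}

\subsection{Beams in a potential}
For a bounded function $V$ we put $V_n=\vartheta(nh|D|)V$ and
\[
\mathcal U_n[V]=\sum_{k=0}^n(-E_nV_n)^ku_n,\qquad\mathcal U[V]=\sum_n\mathcal U_n[V].
\]

\begin{lemma}\label{lem:dress}
Uniformly for complex $V$ in bounded subsets of $C_b^{2d+2}(\R^d)$,
\[
\|(hD)^\alpha(\mathcal U_n[V]-u_n)\|_\infty\lesssim m^{1/2}h^{3/2},
\]
the function $(Q+V_n)\mathcal U_n[V]$ is negligible in $H^1_h$, and $[V_nu_n]_l$ is negligible for every $l$. If $V,Z\in\Sch$, then $\mathcal U[V]-u_\circ$ and the derivative $\mathcal U'[V]Z$ belong to $\Sch$.
\end{lemma}

\begin{proof}
Fix $\beta$, and let $Y=(x_\beta,\xi_\beta)$ and $t_k=(-E_nV_n)^k\varphi_\beta$. All $(hD)^\alpha V_n$ are bounded in $C_b^{2d+2}$. So each factor $E_nV_n$ gains $CRh^{3/2}$ in the norm $\sum_{|\alpha|\leq N}\|(hD)^\alpha\cdot\|_{Y,2d+2}$. By the Sobolev inequality,
\[
|(hD)^\alpha t_k|\lesssim m^{-1/2}(CRh^{3/2})^k\langle(x-x_\beta)/r\rangle^{-d-1}.
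\]
Summing over $k\geq1$ and $\beta$ gives the first claim. Next,
\[
(Q+V_n)\sum_{k\leq n}t_k=Q\varphi_\beta+\sum_{k<n}(1-QE_n)V_nt_k+V_nt_n .
\]
Given $N$, the terms with $k\geq N+2$ add up to $O(h^N)$. Multiplication by $V_n$ does not enlarge supports, and it shifts frequencies by at most $2/(nh)$. So for fixed $k$, $V_nt_k$ is concentrated on
\[
\{|y-x_\beta|\leq C_kh^{1/4},\ h|\eta-\xi_\beta|\leq C_k/n\}.
\]
By~\eqref{eq:sep}, this set stays away from $\Bc_n(h^{1/9})$ for large $n$. Thus~\eqref{eq:par} shows that the remaining terms are negligible. The case $k=0$ gives the claim on $[V_nu_n]_l$, which vanishes unless $l-n$ is bounded. Finally, if $V\in\Sch$, then $V_n$ is negligible on $\Omega_n(4)$ with all its derivatives, and the same holds for $Z$.
\end{proof}

\section{The spectral flow approach}\label{sec:flow}

\subsection{From a nodal partition to an operator}
We call a real function $u$ \emph{regular} if $u-u_\circ\in\Sch$ and $|u|+|\nabla u|\geq c\langle x\rangle^{-C}$ on $\R^d$. Regular functions exist. Indeed, by Lemma~\ref{lem:gen}(c) and Sard's theorem, we may subtract from $u_\circ$ a suitable small constant times a cutoff to a large ball.

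\begin{lemma}\label{lem:fit}
If $u_1$ is regular, there are a regular $u$ with the same sign everywhere and a real $V\in\Sch$ such that $(Q+V)u=0$. For any such pair $(u,V)$, every $f\in C_c^\infty$ can be written as $(Q+V)w+Zu$ with $w,Z\in C_c^\infty$.
\end{lemma}

\begin{proof}
For $f\in\Sch$ and $K\geq1$, the function $b=f/(2\nabla u_1\cdot A\nabla u_1+Ku_1^2)$ is in $\Sch$, and $Q(bu_1^2)+f\in u_1\Sch$. Take $f=Qu_1$, and $K$ so large that $|bu_1|\leq1/2$. Then $u=u_1+bu_1^2$ and $V=-Qu/u$ have the required properties. The second assertion follows from the same computation, with $u$ in place of $u_1$ and $w=-bu^2$.
\end{proof}

\subsection{Reaching the Courant sharp situation}
Let $\varpi=\langle x\rangle^{-d-1}$, and let $\mathcal D$ be the space of $f\in L^2(\varpi\,dx)$ with $\nabla f\in L^2$. On the cube $C_L=[-L/2,L/2]^d$ we have the Hardy--Poincar\'e inequality
\begin{equation}\label{eq:hardy}
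\int_{C_L}|x|^{-2}|f-\bar f|^2\leq C\int_{C_L}|\nabla f|^2,
\end{equation}
where $\bar f$ is the mean and, by scaling, $C$ does not depend on $L$. It shows that $\mathcal D$ is compactly embedded in $L^2(\varpi\,dx)$. For $V\in\Sch$ we denote by $\nu_1\leq\nu_2\leq\dots$ the eigenvalues in $L^2(\varpi\,dx)$ of the form
\[
\mathfrak q(f)=\int\nabla f\cdot A\nabla f+Vf^2,\qquad f\in\mathcal D.
\]

\begin{proposition}\label{prop:flow}
There are a regular $u_*$ and a real $V_*\in\Sch$ such that $(Q+V_*)u_*=0$, $\nu_3>0$, and $\mathfrak q(f)<0$ for some $f\in C_c^\infty$.
\end{proposition}

\begin{proof}
Let $(u,V)$ be as in Lemma~\ref{lem:fit}, put $U=e^{-\Phi}u$, and let $\Gamma$ be its nodal set, a smooth hypersurface.

\emph{Step 1: the Dirichlet problem on the partition.} Consider a ball of radius $h^{1/4}$ in $\Omega_n(1)$, and averages against a smooth bump function on it. The average of $u$ is negligible. By Lemma~\ref{lem:gen}(b), the average of $u^2$ is at least $c$. Since $|u|\lesssim m^{1/2}$, each sign of $u$ occupies a fraction $\gtrsim m^{-1}$ of the ball. If $f\in\mathcal D$ vanishes on $\Gamma$, we apply the Poincar\'e inequality to $f1_{\pm u>0}$ on such balls and use that $mh^{1/2-\epsilon}\to0$. We obtain $f\in H^1_0(\R^d\setminus\Gamma)$.

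By the ground state representation and Fatou's lemma,
\[
\mathfrak q(f)\geq\int U^2\,\nabla(f/U)\cdot A\nabla(f/U)
\]
for such $f$. Moreover, $\mathfrak q$ vanishes on the restriction of $U$ to each nodal domain. Hence the form $\mathfrak q_\infty$, obtained by imposing a Dirichlet condition on $\Gamma$, is nonnegative, and the dimension of its kernel is the number of nodal domains. In particular, this number is finite.

\emph{Step 2: two nodal domains.} If there are at least three domains, one of them has two different neighbors. We join these by an embedded arc through it, transversal to $\Gamma$ at the ends. We then change the sign on a thin tube around the arc, and round off the corners. As $d\geq3$, the domain containing the arc stays connected, so the number of domains drops by one. The new hypersurface is the zero set of a regular function which equals $u$ outside a compact set. Repeating this and applying Lemma~\ref{lem:fit}, we may assume that there are exactly two nodal domains.

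\emph{Step 3: the flow.} Following~\cite{BCM,HS}, we introduce for $\sigma\geq1$
\[
\mathfrak q_\sigma(f)=\mathfrak q(f)+\int_\Gamma a_\sigma\frac{\nabla U\cdot A\nabla U}{|\nabla U|}f^2\,dS,\qquad a_\sigma=\sigma\vartheta(|x|/\sigma).
\]
These forms increase to $\mathfrak q_\infty$. By the compact embedding, their eigenvalues increase to those of $\mathfrak q_\infty$. The third one has a positive limit, so we can fix $\sigma$ for which it is positive.

\emph{Step 4: smoothing.} Let $G\geq0$ be smooth, even, supported in $\{1\leq|s|\leq2\}$, and such that $\int(G''+2G'/s)\,ds=2\int Gs^{-2}ds=1$. Put $g=\delta a_\sigma G(U/\delta)$, which vanishes near $\Gamma$. Then $Ue^g$ is annihilated by $P+V_\delta$, where
\begin{align*}
V_\delta-V&=\dv A\nabla g+\nabla g\cdot A\nabla g+2U^{-1}\nabla U\cdot A\nabla g\\
&=\delta^{-1}a_\sigma(\nabla U\cdot A\nabla U)\,(G''+2G'/s)\big|_{s=U/\delta}+O(1).
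\end{align*}
Both terms are supported in $\{|U|\leq2\delta,\ |x|\leq2\sigma\}$. By the coarea formula, the form with potential $V_\delta$ converges in norm to $\mathfrak q_\sigma$ as $\delta\to0$. We take $u_*=ue^g$ and $V_*=V_\delta$ with $\delta$ small, so that $\nu_3>0$.

The positive part of $Ue^g$ lies in $H^1$ and has zero energy, but it is not a solution. So $\mathfrak q$ takes negative values on $H^1$, hence on $C_c^\infty$.
\end{proof}

\section{The periodization construction}\label{sec:per}

In this section $L$ is a large even integer or $\infty$. We write $J=L\Z^d\setminus0$, with $J=\emptyset$ if $L=\infty$, and
\[
\tau_jf=f(\cdot-j),\qquad\Per_LZ=Z+\sum_{j\in J}\tau_jZ .
\]
We fix a partition of unity $1=\chi_*+\sum_{n\geq n_0+4}\chi_n$, where $\chi_*\in C_c^\infty$, and the $\chi_n$ are supported in $\Omega_n(1)$ and have uniformly bounded derivatives.

\subsection{The interaction between two sheets}
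For $j\in J$ and $w\in\{w_0,w_1\}$, let
\[
\Theta_j^w=\vartheta\bigl(w^{-1/2}|x-x_j|\bigr)\,\vartheta\bigl(w^{-1/2}h|D|\bigr)\,\vartheta\bigl(w^{-1/2}|x-x_j|\bigr).
\]
The next lemma says that the potential $\Per_L(\rho^{-1}u_\circ g)$, multiplied by $u_\circ$, reproduces $g$ near the bad set, up to an explicit contribution from the points $x_j$.

\begin{lemma}\label{lem:sheets}
Let $g=\Tc_n^*G$, with $G$ supported in $\Bc_n(w)$ over $\Omega_n(2)$, and let $Z=\rho^{-1}u_\circ g$. Then
\[
[u_\circ Z-g]_l+\sum_{j\in J}\Bigl[u_\circ\tau_jZ-\tau_j\bigl(\rho^{-1}u_\circ\Theta_j^w(u_\circ^jg)\bigr)\Bigr]_l\lesssim m^{-1}\|G\|.
\]
If $|l-n|$ exceeds a fixed constant, the left-hand side is $O(2^{-N\max(l,n)})\|G\|$ for every $N$.
\end{lemma}

\begin{proof}
By supports, only $O(2^{d\max(l,n)/M})$ values of $j$ contribute. Suppose first that $|l-n|$ is large. Then the subtracted terms do not contribute, again by supports. By~\eqref{eq:sep}, $Z$ has frequencies in $c2^n\leq|\xi|\leq C2^n$, up to an error which is negligible in every Sobolev norm. The same is true, with $l$ instead of $n$, for $u_\circ\Tc_l^*G'$ when $G'$ is supported in $\Bc_l(2^{-l/9})$. The two annuli are disjoint, and the last claim follows by duality.

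Now let $|l-n|\leq C$. We apply Schur's test to the kernel of the $j$th term, between $Y=(y,\eta)\in\Bc_n(w)$ and $Y'=(y',\eta')\in\Bc_l(2^{-l/9})$. For $j\neq0$ this kernel is
\[
\sum_{\beta,\beta'}\bigl\langle\rho^{-1}\varphi_\beta(1-\Theta_j^w)(\varphi^j_{\beta'}\gamma_Y),\,\gamma^j_{Y'}\bigr\rangle .
\]
For $j=0$ we omit $\Theta_j^w$ and the pairs with $\beta'=\bar\beta$, since these add up to $g$. By~\eqref{eq:packet} and integration by parts, each summand is $\lesssim m^{-1}\langle h^{\epsilon-1/2}\delta\rangle^{-N}$, where
\[
\delta=|x_\beta-y|+|x_{\beta'}-y-j|+|y'-y-j|+h|\eta'-\eta-\xi_\beta-\xi_{\beta'}|.
\]
Its integral with respect to $Y$, or to $Y'$, is therefore $\lesssim m^{-1}$. For $j\neq0$ the summand is negligible if $|y-x_j|+h|\eta+\xi_{\beta'}|\leq w^{1/2}/2$.

For fixed $Y$, every summand which is not negligible is thus counted in Lemma~\ref{lem:gen}(a), so there are at most $K$ of them. For fixed $Y'$ we apply the same lemma to $(y',-\eta')$, $-j$ and the pair $(\beta',\beta)$. Here we use that $x_{-j}=x_j+j$, and that $\eta'-\xi_\beta=\eta+\xi_{\beta'}$ up to $\delta/h$.
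\end{proof}

\subsection{The exceptional points}
Let $S_j=\Psi_j''(x_j)$, let $G_j$ be the $L^2$-normalized multiple of $\exp(-\frac12(x-x_j)\cdot S_j(x-x_j))$, and put
\[
e_j=\vartheta(|x-x_j|)\,G_j\,u_\circ^j/\rho^j .
\]
Note that $\tau_jG_j=G_{-j}$. Hence $\tau_j(\rho^{-1}u_\circ G_j)=e_{-j}$ on the unit ball around $x_{-j}$.

\begin{lemma}\label{lem:exc}
Let $j\in J$ with $x_j\in\Omega_n(2)$, let $g\in L^2$, and put $c=\Theta_j^{w_0}(u_\circ^jg)$ and $a=\langle c,G_j\rangle$. There is a function $z$ supported in $B(x_j,1)$, given by a real linear operator applied to $g$, such that
\[
|a|\lesssim\|g\|,\qquad\|z\|_{H^2_h}\lesssim m^{1/2}h^{3/2}\|g\|,\qquad\|Qz\|\lesssim m^{1/2}\|g\|.
\]
The functions $Qz$ and $e_j$ are concentrated on $\Bc_n(w_1)$, and
\[
\|\Theta_j^{w_1}(u_\circ^jQz)-(c-aG_j)\|\lesssim m^{-1}\|g\|,\qquad\|\Theta_j^{w_1}(u_\circ^je_j)-G_j\|\lesssim m^{-1}.
\]
\end{lemma}

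\begin{proof}
Expand $(u_\circ^j)^2=\sum\varphi^j_\beta\varphi^j_{\beta'}$. The pairs with $\beta'=\bar\beta$ give $\rho^j$. Those with $h|\xi_\beta+\xi_{\beta'}|\geq10h^{1/60}$ are negligible between functions with frequencies in $h|\xi|\leq3h^{1/60}$. By Lemma~\ref{lem:gen}(b), the remaining pairs have a sum which is pointwise $\lesssim m^{-1}$. This proves the estimate for $e_j$. It also shows that $\|u_\circ^j\Theta_j^{w_0}\|\lesssim1$, and that the same holds with differentiated cutoffs. By duality,
\[
\|\partial^\alpha c\|\lesssim h^{-19|\alpha|/20}\|g\|,
\]
and $c$ is supported in $|x-x_j|\leq2h^{1/20}$.

Let $\mathsf a=\nabla+S_j(x-x_j)$ and $\mathcal L=\mathsf a^*\cdot\mathsf a$. This harmonic oscillator has kernel spanned by $G_j$, and its frequencies lie between $1/(CRh)$ and $C/h$. The vector field
\[
F=\mathsf a\,\mathcal L^{-1}(c-aG_j)
\]
satisfies $\mathsf a^*\cdot F=c-aG_j$ and $\|F\|\lesssim h^{1/2}\|g\|$. Expanding in Hermite functions, we see that a product of $k\geq1$ of the operators $\partial_i$ and $(x-x_j)_i/h$, applied to $F$, has norm
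\begin{equation}\label{eq:moments}
\lesssim h^{-(19/20+\epsilon)(k-1)}\|g\|.
\end{equation}
So $F$ is concentrated on $|x-x_j|+h|\xi|\leq h^{1/25}$. We multiply it by $\vartheta(h^{-1/25}|x-x_j|)$, which is a negligible change.

For a real vector field $X$, to be chosen, and $\theta=\nabla\Phi(x_j)$, we set
\[
z=\sum_\beta a_\beta\varphi_\beta^j,\qquad a_\beta=h^2X\cdot(\i\xi_\beta+\theta).
\]
The function $\varphi=\varphi_\beta^j$ and its conjugate are annihilated by $e^{\Phi^j}Pe^{-\Phi^j}$ up to negligible terms. To the same accuracy, Green's identity gives
\begin{gather*}
\bar\varphi\,Q(a_\beta\varphi)=(\nabla\Psi_j-\nabla)\cdot I_\beta,\\
I_\beta=A\Bigl(|\varphi|^2\nabla a_\beta+a_\beta\bigl(2\i\operatorname{Im}(\bar\varphi\nabla\varphi)+|\varphi|^2\nabla(\Phi^j-\Phi)\bigr)\Bigr).
\end{gather*}
Thus $\sum_\beta I_\beta=\mathsf GX+\sum_\beta A|\varphi^j_\beta|^2\nabla a_\beta$, with a real matrix $\mathsf G(x)$. Terms odd in $\xi_\beta$ cancel, so on the support of $F$
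\[
\mathsf G=-2Ah^2\sum_\beta|\varphi_\beta^j|^2(\xi_\beta\otimes\xi_\beta+\theta\otimes\theta)+O(h^{1/25-\epsilon}).
\]
By our choice of caps, $\mathsf G$ is invertible there, and $|\partial^\alpha\mathsf G^{-1}|\leq C_\alpha h^{-(1/2+\epsilon)|\alpha|}$. We choose $X=\mathsf G^{-1}F$. Since $\nabla\Psi_j=S_j(x-x_j)+O(|x-x_j|^2/h)$, the bounds~\eqref{eq:moments} yield
\begin{equation}\label{eq:diag}
\Bigl\|\sum_\beta\overline{\varphi^j_\beta}\,Q(a_\beta\varphi^j_\beta)-(c-aG_j)\Bigr\|\lesssim h^{1/25}\|g\|.
\end{equation}

We have $|q(x,\xi_\beta)|\leq Ch^{-2}(|x-x_j|+|x+j-x_\beta|)$. Hence
\begin{gather*}
|Q(a_\beta\varphi^j_\beta)|\lesssim m^{-1/2}\langle(x+j-x_\beta)/r\rangle^{-N}\,\widetilde F,\\
\widetilde F=(h^{-1/2}+h^{-1}|x-x_j|)|F|+|\nabla F|+h|\nabla^2F|,
\end{gather*}
and $\|\widetilde F\|\lesssim\|g\|$. This gives the bound for $Qz$. The bound for $z$ follows from $|a_\beta|\leq Ch|X|$ and~\eqref{eq:moments}.

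Both $Qz$ and $e_j$ are concentrated within $Ch^{1/25}$ of points $(x_j,\xi_\beta)$ with $|x_\beta-x_j-j|\leq Ch^{1/25}$. By~\eqref{eq:opp}, and since $h^{1/25}\ll1/R$, these points are within $Ch^{1/25}$ of the bad set. So both functions are concentrated on $\Bc_n(w_1)$.

Finally, expand $u_\circ^jQz$ as a sum over pairs. The operator $\Theta_j^{w_1}$ preserves the diagonal sum~\eqref{eq:diag} and removes the pairs with $h|\xi_\beta+\xi_{\beta'}|\geq10h^{1/60}$, up to negligible errors. By Lemma~\ref{lem:gen}(b), the other pairs have a sum which is pointwise $\lesssim m^{-1}\widetilde F$.
\end{proof}

\subsection{The linear problem}
Let $\Hs^{s,k}$ be the space with norm $\sum_{|\alpha|\leq k}\|\mu^{s-|\alpha|}\partial^\alpha f\|$, and let $\Hs^s=\Hs^{s,0}$. We always assume $s\geq4d$. Suppose that $Z\in\Hs^{s-1/200,k}$ for all $k$. Summing over $j$, we see that $V=\Per_LZ$ is bounded in $H^{s-1/100}$ on unit balls, uniformly in $L$ and in the ball. In particular $V\in C_b^{2d+2}$, and on unit balls
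\begin{equation}\label{eq:high}
\|V-V_n\|_{H^1_h}\lesssim h^{s-1/100}.
\end{equation}
It follows that
\[
K_LZ=\sum_n(V-V_n)u_n
\]
is bounded in $\Hs^{s-1/50,1}$.

\begin{proposition}\label{prop:lin}
There are real linear maps $\mathcal W_L$, $\mathcal Z_L$, $\mathcal C_L$, independent of $s$, with the following properties, uniformly in $L$.
\begin{enumerate}[(i)]
\item $\mathcal W_L\colon\Hs^s\to\Hs^{s+1,2}$ and $\mathcal Z_L\colon\Hs^s\to\Hs^{s-1/200,k}$ are bounded, the latter for all $k$.
\item $\mathcal C_Lf=\sum_{j\in J}c_je_j$, where $(c_j)$ is bounded and $c_{-j}=-c_j$.
\item $Q\mathcal W_L+K_L\mathcal Z_L+\mathcal C_L-1$ is bounded from $\Hs^s$ to $\Hs^{s+1/1000,1}$.
\item As $L\to\infty$, the three maps converge in $L^2_{\mathrm{loc}}$ to those for $L=\infty$, uniformly on bounded subsets of $\Hs^s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_n=\Tc_n^*1_{\Bc_n(w_0)}\Tc_n$ and $g_n=B_n\chi_nf$. For $j\in J$, let $z_{n,j}$ and $a_{n,j}$ be given by Lemma~\ref{lem:exc} with $g=g_n$. They are taken to be zero unless $x_j$ is within distance one of the support of $g_n$. Put
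\begin{gather*}
Z_n=\rho^{-1}u_\circ\Bigl(g_n-\sum_j\bigl(Qz_{n,j}+\tfrac12a_{n,j}e_j\bigr)\Bigr),\qquad\mathcal Z_Lf=\sum_nZ_n,\\
\mathcal C_Lf=\tfrac12\sum_{n,j}a_{n,j}(e_j-e_{-j}),\qquad z=\sum_{n,j}z_{n,j}.
\end{gather*}
Then $\|Z_n\|_{H^k_h}\lesssim m\|\chi_nf\|$ for all $k$. This gives the bound for $\mathcal Z_L$, and (ii) is clear.

Apply Lemma~\ref{lem:sheets} to $g_n$ with $w=w_0$, and to the subtracted terms with $w=w_1$. By Lemma~\ref{lem:exc}, the contributions which $\Theta_j$ transfers to the other sheet add up to
\[
c-(c-a_{n,j}G_j)-\tfrac12a_{n,j}G_j=\tfrac12a_{n,j}G_j,
\]
with an error $\lesssim m^{-1}\|\chi_nf\|$. Multiplication by $\rho^{-1}u_\circ$ costs a factor $m^{1/2}$. Hence
\[
\Bigl[u_\circ\Per_LZ_n-g_n+\sum_j\bigl(Qz_{n,j}+\tfrac12a_{n,j}(e_j-e_{-j})\bigr)\Bigr]_l\lesssim m^{-1/2}\|\chi_nf\|,
\]
with the better bound of Lemma~\ref{lem:sheets} when $|l-n|$ is large. Moreover, $[(1-B_n)\chi_nf]_l$ is negligible, since $h^{1/9}\ll w_0$. By Lemma~\ref{lem:dress}, so is $[K_LZ-u_\circ\Per_LZ]_l$ for $Z=\mathcal Z_Lf$. Therefore
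\[
f'=f-K_L\mathcal Z_Lf-Qz-\mathcal C_Lf
\]
is bounded in $\Hs^{s-1/50}$ and satisfies
\begin{equation}\label{eq:gain}
[f']_l\leq C2^{-l(s+1/600-\epsilon)}\|f\|_{\Hs^s}.
\end{equation}
Let $\tilde\chi_*\in C_c^\infty$ equal $1$ on the support of $\chi_*$, and put
\[
E=\tilde\chi_*(1+P)^{-1}\chi_*+\sum_nE_n\chi_n,\qquad\mathcal W_Lf=Ef'+z .
\]
Lemmas~\ref{lem:par} and~\ref{lem:exc} give the bound for $\mathcal W_L$. The operator in (iii) sends $f$ to $(QE-1)f'$. The part coming from $\chi_*$ has compact support and lies in $H^1$, and the other parts are estimated by \eqref{eq:par} and~\eqref{eq:gain}.

For (iv), note that the points $x_j$, $j\in J$, leave every compact set. Also, $\Per_LZ-Z$ stays bounded and tends to zero locally uniformly.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We proceed in four steps.

\emph{Step 1: the nonlinear map.} With $V=\Per_LZ$, let
\[
\mathcal F_L(w,Z)=(Q+V)\bigl(\mathcal U[V]+w\bigr).
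\]
By the definitions,
\begin{equation}\label{eq:split}
\begin{split}
\mathcal F_L(w,Z)={}&Qw+K_LZ+Vw\\
&+\sum_n(V-V_n)(\mathcal U_n[V]-u_n)+\sum_n(Q+V_n)\mathcal U_n[V].
\end{split}
\end{equation}
Take $(u_*,V_*)$ from Proposition~\ref{prop:flow}. Then $w_*=u_*-\mathcal U[V_*]$ belongs to $\Sch$, and $\mathcal F_\infty(w_*,V_*)=0$. For $f\in\Hs^s$, and for $\zeta=(w',Z')$ in a finite-dimensional subspace of $\Sch^2$, define
\[
\mathcal G_L(f,\zeta)=\mathcal F_L(w_*+w'+\mathcal W_Lf,\ V_*+Z'+\mathcal Z_Lf)+\mathcal C_Lf .
\]
By Lemma~\ref{lem:dress} and~\eqref{eq:high}, the last three terms of~\eqref{eq:split} are then bounded in $\Hs^{s+1,1}$. Together with Proposition~\ref{prop:lin}, this gives
\begin{equation}\label{eq:smoothing}
\mathcal G_L(f,\zeta)=f+\mathcal N_L(f,\zeta),
\end{equation}
where $\mathcal N_L$ maps bounded sets into bounded subsets of $\Hs^{s+1/1000,1}$, uniformly in $L$. This holds for every $s\geq4d$, and also for complex data.

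On each compact subset of $\R^d$, $\mathcal N_L$ is a polynomial in $(f,\zeta)$. Being locally bounded, it is holomorphic. The space $\Hs^{s+1/1000,1}$ is compactly embedded in $\Hs^s$. So the local convergence in Proposition~\ref{prop:lin}(iv) improves to $\mathcal G_L\to\mathcal G_\infty$ in $\Hs^s$, uniformly on bounded sets. By Cauchy's estimates the derivatives converge as well.

\emph{Step 2: solving.} Fix $s=4d$. We have $\mathcal G_\infty(0,0)=0$. The derivative at this point with respect to $f$ is the identity plus a compact operator, so its range is closed and has finite codimension. The derivative in the direction $(w',Z')\in\Sch^2$ is
\[
(Q+V_*)\bigl(w'+\mathcal U'[V_*]Z'\bigr)+Z'u_* .
\]
By Lemmas~\ref{lem:dress} and~\ref{lem:fit}, these functions include all of $C_c^\infty$, which is dense in $\Hs^s$. We can therefore choose the finite-dimensional space so that $D\mathcal G_\infty(0,0)$ is onto. By the inverse function theorem, for large $L$ there is a real solution of $\mathcal G_L(f,\zeta)=0$, and it tends to $0$ as $L\to\infty$.

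By~\eqref{eq:smoothing} and induction, $f\in\Hs^s$ for all $s$. Hence $Z=V_*+Z'+\mathcal Z_Lf$ is in $\Sch$, and $V=\Per_LZ$ is real, smooth and periodic. The function $u=\mathcal U[V]+w_*+w'+\mathcal W_Lf$ satisfies
\[
(Q+V)u=-\sum_{j\in J}c_je_j,\qquad c_{-j}=-c_j .
\]

\emph{Step 3: the compatibility conditions.} Let $U=e^{-\Phi}u$ and $H=P+V$. Since $H$ is symmetric and commutes with the translations by $i\in J$,
\[
\int(HU)\,U^i=\int(HU)\,U^{-i}.
\]
We multiply by $G_i(x_i)e^{\Psi_i(x_i)}$, which is even in $i$. It follows that $(\mathsf Mc)_i$ is even in $i$, where
\[
\mathsf M_{ij}=G_i(x_i)\int e_j\,u^i\,e^{\Psi_i(x_i)-\Psi_i}.
\]
By Proposition~\ref{prop:weight}, $\Psi_i$ is proper and $x_i$ is its only critical point, hence its global minimum. Following the gradient flow for a length $1/2$, we obtain
\[
\Psi_i(x)-\Psi_i(x_i)\geq c(|x|+|i|)^{M-1}\quad\text{for }|x-x_i|\geq1 .
\]
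The $L^2$ norms of $u$ on unit balls grow at most polynomially, uniformly in $L$. Thus $|\mathsf M_{ij}|\leq C\exp(-c(|i|+|j|)^{M-1})$ for $j\neq i$.

For $j=i$, let $n$ be such that $x_i\in\Omega_n(1)$. Near $x_i+i$, the function $u-u_\circ$ is the sum of a term $O(h)$ in $L^\infty$ and a term $O(h^{4d})$ in $L^2$. Using also Taylor's formula for $\Psi_i$, and then Lemma~\ref{lem:exc}, we get
\[
\mathsf M_{ii}=\int e_i\,u_\circ^i\,G_i+o(1)=1+o(1)
\]
as $L\to\infty$, uniformly in $i$. Hence $\|\mathsf M-I\|<1$ on $\ell^\infty(J)$ for large $L$. Since $c$ is odd and $\mathsf Mc$ is even,
\[
2c_i=(c-\mathsf Mc)_i-(c-\mathsf Mc)_{-i},
\]
and this forces $c=0$. So $HU=0$, and $U\neq0$ because $\mathsf M_{ii}\neq0$. By Lemma~\ref{lem:cover}, $0$ is an eigenvalue of every $H_\kb$.

\emph{Step 4: the label.} As $L\to\infty$, we have $V\to V_*$ locally uniformly. Also $|V|\leq C\varpi$ on $C_L$, since $|Z|\leq C\mu^{-1}$ uniformly in $L$. The test function from Proposition~\ref{prop:flow} then shows that $\lambda_1(\kb)<0$ for all $\kb$, if $L$ is large.

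Suppose that, along a sequence $L\to\infty$, the form of $H$ on $H^1(C_L)$ is nonpositive on a three-dimensional subspace. Choose $f_L$ in this subspace, normalized in $L^2(C_L,\varpi\,dx)$ and orthogonal there to the first two eigenfunctions of $\mathfrak q$. Then $\nabla f_L$ is bounded in $L^2(C_L)$, and by~\eqref{eq:hardy} no weighted mass escapes to infinity. A subsequence converges locally to a normalized $f\in\mathcal D$ which is orthogonal to the two eigenfunctions and satisfies $\mathfrak q(f)\leq0$. This contradicts $\nu_3>0$.

Multiplication by $e^{\i\kb\cdot x}$ embeds the form domain of $H_\kb$ in $H^1(C_L)$. Thus $\lambda_3(\kb)>0$ for all $\kb$ when $L$ is large, and the eigenvalue $0$ must be $\lambda_2(\kb)$. \qed

\subsection{Proof of Theorem~\ref{thm:LB}}
Let $H$ be as in Theorem~\ref{thm:main}, and let $\phi>0$ be its periodic ground state, with eigenvalue $\lambda_1(0)<0$. For the equation
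\[
H\psi+(\det A)^{1/(d-2)}\psi^{(d+2)/(d-2)}=0
\]
on the torus, a small multiple of $\phi$ is a subsolution and a large constant is a supersolution. So there is a smooth positive periodic solution $\psi$. Define $g$ by $\sqrt{\det g}\;g^{-1}=\psi^2A$. Then
\[
\sqrt{\det g}=(\psi^{2d}\det A)^{1/(d-2)}=-\psi H\psi .
\]
For every $f$ satisfying the Bloch condition with parameter $\kb$, integration by parts over a period cell gives
\[
\langle H(\psi f),\psi f\rangle=\int\bigl(|\nabla_gf|^2-|f|^2\bigr)\,dv_g .
\]
Hence $-\Delta_g-1$ has one negative eigenvalue and a one-dimensional kernel on each Bloch space. Its second band function is therefore constant.

By Moser's theorem~\cite{Mos}, a diffeomorphism of the torus isotopic to the identity makes the volume density constant. Its lift commutes with the period translations, so the band functions are unchanged. A dilation brings the period lattice to $\Z^d$. \qed

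\appendix
\section{Examples: The flat metric and the plane}\label{app}

We check in two cases, where flat bands are known not to exist, that no weight has properties (i) and (ii) of Proposition~\ref{prop:weight}.

Let first $A=I$. For large $p\in\R^d$, the function $\Phi(x)-p\cdot x$ has a minimum at a point far from the origin. There $\Phi''\geq0$, so~\eqref{eq:bracket} gives $\kappa\leq0$ on the whole characteristic sphere, contrary to (ii).

Next, let $d=2$ and let $A$ be arbitrary. Now $\Sigma_x$ consists of two opposite points, so $b_\Phi$ equals its mean~\eqref{eq:mean}, which is $|\nabla_g\Phi|^2\Delta_g\Phi$. Property (ii) would make $\Phi$ superharmonic outside a compact set. The flux of $\nabla_g\Phi$ through the level curves $\{\Phi=t\}$ would then decrease with $t$, whereas by (i) it tends to infinity.

\end{document}
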